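\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,esint,enumerate,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{assG}{Assumption (G)}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\osc}{osc}

\title[Rectifiability of measure data for quasilinear systems]{Rectifiability of measure data and removable sets\\ for Lipschitz solutions of quasilinear systems}
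\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider measure data systems of Uhlenbeck type with Orlicz growth, including the $p$-Laplace system for every $1<p<\infty$. We prove that if a solution is Lipschitz, then its datum is rectifiable on the set where its lower $(n-1)$-density is positive. This gives a theorem of Vitushkin type for nonlinear systems: a closed set of finite $(n-1)$-measure, with positive lower density almost everywhere, is removable for Lipschitz solutions if and only if it is purely unrectifiable.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Objectives}

This paper asks which $\R^m$-valued measures $\mu$ can be the datum of a Lipschitz solution $u:\Omega\to\R^m$ to
\begin{equation}\label{eq:mu}
-\dv\cA(Du)=\mu\quad\text{in }\Omega,\qquad \cA(\xi):=\frac{g(|\xi|)}{|\xi|}\,\xi .
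\end{equation}
Here $\Omega\subset\R^n$ is open, $n\ge2$ and $m\ge1$. The model case $g(t)=t^{p-1}$ is the $p$-Laplace system.

Nonlinear potential theory gives a sufficient condition, through the estimate
\begin{equation}\label{eq:riesz}
g(|Du(x)|)\lesssim\int_0^R\frac{|\mu|(B_r(x))}{r^{n-1}}\,\frac{dr}{r}+g\Big(\fint_{B_R(x)}|Du|\Big).
\end{equation}
It was proved for equations in \cite{KM13,Ba}, for the $p$-Laplace system with $p>2$ by Kuusi and Mingione \cite{KM18}, and for systems with superquadratic Orlicz growth by Chlebicka, Kim and Weidner \cite{CKW}. In the other direction, a bounded gradient forces $|\mu(B_r)|\lesssim r^{n-1}$. The critical data are therefore those with $|\mu|(B_r(x))\approx r^{n-1}$. For them the potential in \eqref{eq:riesz} diverges, although the gradient may well be bounded, as the function $|x_n|$ shows.

For the Laplacian, the critical case is decided by geometry. This is the subject of Vitushkin's conjecture and of the David--Semmes problem. In the plane they were solved by Mattila, Melnikov and Verdera \cite{MMV} for Ahlfors regular sets, and by David \cite{Da} and David and Mattila \cite{DM} for sets of finite length. In higher dimensions the case of positive lower density is due to Nazarov, Tolsa and Volberg \cite{NTV1,NTV2}, and that of zero lower density to Eiderman, Nazarov and Volberg \cite{ENV}. Linear equations with H\"older coefficients are treated in \cite{PPT}. See \cite{To} for a recent survey.

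All these works represent the gradient as a singular integral of the datum, and \eqref{eq:mu} has no such representation. Nor does it help to regard $g(|Du|)/|Du|$ as a given coefficient, since for measurable coefficients the link between potential theory and rectifiability breaks down \cite{DMay}. On the nonlinear side, Kilpel\"ainen and Zhong \cite{KZ} characterized the removable sets for scalar $p$-harmonic functions of class $C^{0,\alpha}$, $\alpha<1$, where only size matters. Their proof rests on the obstacle problem and the comparison principle, which systems lack. Our aim is to prove the geometric theorem for the system \eqref{eq:mu} in the Lipschitz class. We know of no earlier result of this kind for a nonlinear system.

\subsection{Main results and their consequences}

The following hypothesis is in force throughout. It covers the class of \cite{CKW} and all powers $t^{p-1}$ with $p>1$.

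\begin{assG}
The function $g\in C([0,\infty))\cap C^2((0,\infty))$ vanishes at $0$ and is positive elsewhere. There are $1<p\le q<\infty$ and $\Lambda>0$ such that for all $t>0$
\[
(p-1)g(t)\le tg'(t)\le(q-1)g(t),\qquad t|g''(t)|\le\Lambda g'(t).
\]
We put $G(t):=\int_0^tg$.
\end{assG}

We write $d:=n-1$. Solutions to \eqref{eq:mu} are understood in the sense of distributions. A solution with $\mu=0$ and $G(|Du|)\in L^1_{\rm loc}$ is called \emph{$\cA$-harmonic}. A measure is \emph{rectifiable} if it is absolutely continuous with respect to $\cH^d$ and is carried by countably many rotated Lipschitz graphs. A set is \emph{purely unrectifiable} if it meets each such graph in an $\cH^d$-null set.

\begin{defi}[Removable sets]
A relatively closed set $E\subset\Omega$ is \emph{removable} if, for every open $\Omega'\subset\Omega$, each locally Lipschitz map $u:\Omega'\to\R^m$ that is $\cA$-harmonic in $\Omega'\setminus E$ is $\cA$-harmonic in $\Omega'$.
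\end{defi}

Our first theorem places no restriction on the support or the direction of the datum.

\begin{theo}[Rectifiability of the datum]\label{theo:rect}
Let $\mu$ be an $\R^m$-valued Radon measure in $\Omega$, and let $u$ be a locally Lipschitz solution to \eqref{eq:mu}. Then the restriction of $|\mu|$ to
\[
\Sigma:=\Big\{x\in\Omega:\ \liminf_{r\to0}\frac{|\mu|(B_r(x))}{r^{n-1}}>0\Big\}
\]
is rectifiable.
\end{theo}

\begin{theo}[Removability criterion]\label{theo:rem}
Let $E\subset\Omega$ be relatively closed with $\cH^d(E)<\infty$, and assume that
\begin{equation}\label{eq:dens}
\liminf_{r\to0}r^{-d}\,\cH^d(E\cap B_r(x))>0\quad\text{for $\cH^d$-a.e. }x\in E.
\end{equation}
Then $E$ is removable if and only if it is purely unrectifiable.
\end{theo}

Condition \eqref{eq:dens} holds for all Ahlfors $d$-regular sets. Within the class of Theorem~\ref{theo:rem}, removability depends neither on $g$ nor on $m$. Theorem~\ref{theo:rect} also identifies a case where the divergence of the potential in \eqref{eq:riesz} reflects an actual blow-up of the gradient.

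\begin{coro}\label{coro}
Let $E$ be as in Theorem~\ref{theo:rem} and purely unrectifiable, and let $\mu=f\,\cH^d|_E$ with $f\in L^1(\cH^d|_E;\R^m)$. Then every solution to \eqref{eq:mu} has unbounded gradient in each ball in $\Omega$ that meets $\spt\mu$.
\end{coro}

We do not treat zero lower density. For the Laplacian, \eqref{eq:dens} can be dropped thanks to \cite{ENV}. Whether it can be dropped for systems remains open.

\subsection{Methods}

Besides interior $C^1$ estimates, the proof of Theorem~\ref{theo:rect} uses one feature of the radial structure: Uhlenbeck's observation \cite{Uh} that $G(|Du|)$ is a subsolution of a scalar equation away from the datum. We combine it with two successive extremal choices.

First we maximize the length of the gradient over a compact family of blow-ups. A maximizer is affine on one component of the complement of the support of its datum, and the boundary of that component produces flat blow-ups. Among these we then minimize the density of the datum. This is done in Section~\ref{sec:blow}. The use of blow-ups in removability problems goes back to Mattila \cite{Ma} and Mattila and Paramonov \cite{MP}, and the closure property of our family is modelled on Preiss \cite{Pr}.

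One flat blow-up is far from enough for rectifiability. In Section~\ref{sec:comp} we prove a logarithmic estimate showing that an almost maximal gradient stays almost maximal down to most of the boundary of a Lipschitz domain. The integration by parts is of the kind used by Kenig and Pipher \cite{KP}. No Carleson condition on the coefficients is needed here, because their oscillation is absorbed by the Hessian term in Uhlenbeck's inequality. The datum need not vanish in the domain, so we first approximate $u$ by $\cA$-harmonic maps with an error that is linear in the mass. As in \cite{KM18,CKW}, this is done by linearizing in the nondegenerate regime.

In Section~\ref{sec:proofs} we start from the flat blow-up of least density and stop when flatness is lost. The gradient is still almost maximal at most stopping cubes, so each of them carries at least the minimal density. The total mass then leaves no room for any loss of flatness. This way of spending mass is inspired by David and Jerison \cite{DJ}. The `only if' part of Theorem~\ref{theo:rem} is a scalar statement, proved in Appendix~\ref{app}.

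\section{Preliminaries}

\subsection{Notation}

Points of $\R^n$ are written $x=(z,x_n)$ with $z=\pi x\in\R^d$. Distances to cubes in $\R^d$ are taken in the maximum norm. We put $Q_0:=[0,1)^d$, and dyadic cubes are half-open. For a cube $I$ we denote by $\ell_I$ its side and by $\lambda I$ its closed concentric dilate. Concentric dilates of balls are also written $\lambda B$. The Hardy--Littlewood maximal operator on $\R^d$ is $\cM$. For a set $U$ of locally finite perimeter, $\partial^*U$ is the reduced boundary and $N_U$ the inner normal. We use standard facts on densities and perimeters from \cite{AFP}, and standard estimates for linear elliptic equations and systems from \cite{GM}.

The system \eqref{eq:mu} is invariant under rotations and under the rescaling
\begin{equation}\label{eq:scale}
u_{x,r}(y):=\frac{u(x+ry)-u(x)}{r},\qquad \mu_{x,r}(A):=r^{-d}\mu(x+rA).
\end{equation}

\subsection{On the vector field}

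By Assumption (G), $\cA$ is $C^2$ away from the origin, and $\partial\cA(\xi)$ is symmetric with eigenvalues comparable to $g(|\xi|)/|\xi|$. Integration along segments gives
\begin{equation}\label{eq:mono}
(\cA(\xi)-\cA(\zeta)):(\xi-\zeta)\ge c\,\frac{g(|\xi|+|\zeta|)}{|\xi|+|\zeta|}\,|\xi-\zeta|^2 .
\end{equation}
For $\xi\in\R^{m\times n}\setminus\{0\}$ define the symmetric $n\times n$ matrix
\[
\cB(\xi):=\mathrm{Id}+\varkappa(|\xi|)\frac{\xi^T\xi}{|\xi|^2},\qquad \varkappa(t):=\frac{tg'(t)}{g(t)}-1\in[p-2,q-2].
\]
It is a $C^1$ function of $\xi$, with eigenvalues between $\min\{1,p-1\}$ and $\max\{1,q-1\}$.

\subsection{Solutions to the homogeneous system}

We use the following theorem of Uhlenbeck \cite{Uh}, in the form given by Diening, Stroffolini and Verde \cite{DSV}.

\begin{prop}\label{prop:reg}
Let $v$ be $\cA$-harmonic in $B_1$ with $\int_{B_1}G(|Dv|)\le K$, and let $0<\lambda<1$. Then $Dv$ is bounded and H\"older continuous in $B_\lambda$, with constants depending only on $n,m,g,K,\lambda$.
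\end{prop}

If in addition $|Dv|\ge a>0$, then Schauder theory for the differentiated system gives $v\in C^2$, with a bound in $B_\lambda$ that also depends on $a$.

\begin{lem}[Uhlenbeck's inequality]\label{lem:uh}
If $v$ is $\cA$-harmonic, then weakly in $\{Dv\ne0\}$
\begin{equation}\label{eq:uh}
\dv\big(\cB(Dv)\,DG(|Dv|)\big)\ge\min\{1,p-1\}\,\frac{g(|Dv|)}{|Dv|}\,|D^2v|^2 .
\end{equation}
If $|Dv|$ attains a positive maximum in a connected open set, then $v$ is affine there.
\end{lem}

\begin{proof}
Differentiate the system in $x_k$, multiply by $\partial_kv$ and sum over $k$. The left-hand side of \eqref{eq:uh} then equals
\[
\frac{g(|Dv|)}{|Dv|}\Big(|D^2v|^2+\varkappa(|Dv|)\,\big|D|Dv|\big|^2\Big),
\]
which gives the inequality. By the strong maximum principle, the set where a positive maximum of $|Dv|$ is attained is open. Hence $|Dv|$ is constant, and \eqref{eq:uh} yields $D^2v=0$.
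\end{proof}

\subsection{Solutions with bounded gradient}

\begin{lem}\label{lem:basic}
Suppose that all maps below have gradient bounded by $M$.
\begin{enumerate}[(i)]
\item If $u$ solves \eqref{eq:mu}, then $|\mu|\ll\cH^d$, and $|\mu(B_r)|\le C(n)g(M)r^d$ for every ball $B_r\Subset\Omega$.
\item If $u$ is $\cA$-harmonic outside a relatively closed set $E$ with $\cH^d(E)<\infty$, then it solves \eqref{eq:mu} for a measure with $|\mu|\le C\cH^d|_E$.
\item Let $u_k$ solve \eqref{eq:mu} with data $\mu_k$ of locally uniformly bounded variation. If $u_k\to v$ locally uniformly and $\mu_k\rightharpoonup\mu$, then $Du_k\to Dv$ in $L^1_{\rm loc}$, and $v$ solves \eqref{eq:mu} with datum $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
The bound on $\mu(B_r)$ follows by testing with radial cutoffs that increase to $1_{B_r}$. Let $K$ be compact. Covering $K$ by small balls, we find Lipschitz functions $0\le\zeta_k\le1$, equal to $1$ near $K$, whose supports shrink to $K$ and which satisfy $\limsup_k\int|D\zeta_k|\le C\cH^d(K)$. Testing with $\zeta_k$ shows that $\mu(K)=0$ if $\cH^d(K)=0$. This proves (i).

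For (ii), test with $(1-\zeta_k)\vp$, where $\vp\in C_c^\infty$ and $K=E\cap\spt\vp$. In the limit,
\[
\Big|\int\cA(Du):D\vp\Big|\le C\|\vp\|_\infty\,\cH^d(E\cap\spt\vp).
\]

For (iii), let $\chi\ge0$ be a cutoff. Testing with $\chi(u_k-v)$ and using $Du_k\rightharpoonup Dv$, we get $\int\chi(\cA(Du_k)-\cA(Dv)):(Du_k-Dv)\to0$. By \eqref{eq:mono}, $Du_k\to Dv$ locally in measure, which suffices.
\end{proof}

\section{Comparison results}\label{sec:comp}

In this section we replace $Du$ by a continuous field $P$ that almost satisfies \eqref{eq:uh}, and we derive a boundary estimate for it. The main results are Propositions~\ref{prop:approx} and~\ref{prop:log}. We fix numbers $0<L\le M$ and a solution $u$ to \eqref{eq:mu} with $|Du|\le M$. All constants depend only on $n,m,g,L,M$.

\subsection{Approximation with a linear error}

Energy comparison alone gives an error of the order of the square root of the mass, which cannot be summed over scales. We need the following sharper statement.

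\begin{prop}\label{prop:approx}
There are $\delta_1,C_1>0$ with the following property. Let $B_{8r}\Subset\Omega$, and suppose that for some matrix $\xi$ with $L/2\le|\xi|\le2L$,
\[
r^{-d}|\mu|(B_{8r})\le\delta_1,\qquad\fint_{B_{8r}}|Du-\xi|\le\delta_1 .
\]
Then there is an $\cA$-harmonic map $v$ in $B_{3r}$ with $|Dv|\le3M$ and
\[
\int_{B_{3r}}|u-v|\le C_1r^2|\mu|(B_{8r}).
\]
\end{prop}

\begin{proof}
We may take $r=1$. Put $\Theta:=|\mu|(B_8)$, and let $w$ minimize $\int_{B_8}G(|Dw|)$ with the boundary values of $u$. Projection onto a closed ball containing $u(B_8)$ does not increase the energy, so $|u-w|\le C$. Since $\cA(Du)$ is bounded, approximation gives $|\int\cA(Du):D\vp|\le\Theta\|\vp\|_\infty$ for all bounded $\vp\in W^{1,1}_0(B_8)$. Hence
\[
\int_{B_8}(\cA(Du)-\cA(Dw)):(Du-Dw)\le C\Theta .
\]
By Proposition~\ref{prop:reg}, $Dw$ is uniformly bounded and H\"older continuous in $B_7$. By \eqref{eq:mono}, it is as close to $\xi$ in $L^1(B_7)$ as we wish once $\delta_1$ is small. So we may assume $|Dw-\xi|\le L/8$ in $B_7$. Using \eqref{eq:mono} again, we see that $h:=u-w$ satisfies
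\[
\int_{B_7}|Dh|^2\le C\Theta .
\]

The tensor $\mathbb A:=\partial\cA(Dw)$ is symmetric, uniformly positive definite and uniformly Lipschitz in $B_6$. Moreover $|\cA(Du)-\cA(Dw)-\mathbb ADh|\le C|Dh|^2$. This follows from Taylor's formula where $|Dh|\le L/8$, and from boundedness elsewhere. Therefore
\begin{equation}\label{eq:lin}
\Big|\int_{B_6}\mathbb ADh:D\vp\Big|\le C\Theta\|D\vp\|_\infty
\end{equation}
for all Lipschitz $\vp$ vanishing on $\partial B_6$.

Let $h_1$ solve $\dv(\mathbb ADh_1)=0$ in $B_6$ with the boundary values of $h$. Let $\vp\in W^{1,2}_0(B_6)$ solve $-\dv(\mathbb AD\vp)=(h-h_1)/|h-h_1|$, with right-hand side $0$ where $h=h_1$. Linear theory gives $\|D\vp\|_\infty\le C$. By \eqref{eq:lin} and the interior gradient estimate,
\[
\int_{B_6}|h-h_1|\le C\Theta,\qquad\sup_{B_5}|Dh_1|\le C\|Dh\|_{L^2(B_6)}\le C\Theta^{1/2}.
\]
Put $w_1:=w+h_1$. Then $\int_{B_5}|u-w_1|\le C\Theta$, and $|Dw_1-\xi|\le L/4$ in $B_5$ for small $\delta_1$. By Taylor's formula, $\dv\cA(Dw_1)=\dv R$ in $B_5$ with $|R|\le C\Theta$.

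Finally let $v$ be the $\cA$-harmonic map in $B_5$ with the boundary values of $w_1$, and put $Y:=|Dv-Dw_1|$. Testing with $v-w_1$ and using \eqref{eq:mono}, we get
\[
\int_{B_5}\min\{Y,Y^2\}\le C'\Theta\int_{B_5}Y .
\]
We have $\min\{Y,Y^2\}\ge aY-a^2$ for $0\le a\le1$. The choice $a=2C'\Theta$ gives $\int_{B_5}Y\le C\Theta$, and Poincar\'e's inequality gives the required estimate. By Proposition~\ref{prop:reg}, $|Dv-\xi|\le L$ in $B_3$ if $\delta_1$ is small. Thus $|Dv|\le3M$ there.
\end{proof}

\subsection{A regularized gradient}\label{ssec:P}

By Proposition~\ref{prop:reg} we can fix $0<\kappa\le1/100$ such that every $\cA$-harmonic map $v$ in $B_{1/\kappa}$ with $|Dv|\le M$ satisfies
\begin{equation}\label{eq:kappa}
\osc_{B_{20}}Dv\le\min\{\delta_1/2,\,L/8\}.
\end{equation}
Let $S\subset\Omega$ be compact and nonempty. Choose \emph{Whitney balls} $B^j=B_{r_j}(y_j)$, with $r_j=\kappa\dist(y_j,S)$, such that the balls $\frac12B^j$ cover $\R^n\setminus S$ and the balls $20B^j$ have bounded overlap. Let $\chi_j\in C_c^\infty(B^j)$ be a partition of unity on $\R^n\setminus S$ with $|D\chi_j|\le C/r_j$. We use only balls so close to $S$ that $20B^j\Subset\Omega$.

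Let $v_j$ minimize $\int_{3B^j}|u-v|$ among $\cA$-harmonic maps $v$ in $3B^j$ with $|Dv|\le3M$. A minimizer exists by Lemma~\ref{lem:basic}(iii). Define
\[
P:=\sum_j\chi_jDv_j .
\]
This field is continuous off $S$, and the construction commutes with rotations and with \eqref{eq:scale}. We call $B^j$ \emph{tame} if
\begin{enumerate}[(a)]
\item $\int_{3B^j}|u-v_j|\le C_1r_j^2|\mu|(8B^j)$, and
\item there is $\xi_j$ with $L/2\le|\xi_j|\le2L$ such that $|Dv_i-\xi_j|\le L/4$ in $\frac52B^i$ whenever $B^i\cap B^j\ne\emptyset$.
\end{enumerate}
An open set $\cO$ is \emph{tame} if it is disjoint from $S$ and all balls $B^j$ meeting it are tame. We denote by $\cO^*$ the union of the corresponding balls $20B^j$. It is also disjoint from $S$.

\begin{lem}\label{lem:glue}
Let $\cO$ be tame. Then $P\in C^1(\cO)$, $L/4\le|P|\le3L$ and $|DP|\le C/\dist(\cdot,S)$ in $\cO$. There is a function $\cE\ge0$ with $\int_\cO\cE\le C|\mu|(\cO^*)$ such that
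\begin{equation}\label{eq:glue}
-\int\cB(P)DG(|P|)\cdot D\vp\ge c\int|DP|^2\vp-\int\cE\Big(|D\vp|+\frac{\vp}{\dist(\cdot,S)}\Big)
\end{equation}
for all Lipschitz $\vp\ge0$ with compact support in $\cO$.
\end{lem}

\begin{proof}
We consider only balls that meet $\cO$. By (b), $v_j\in C^2(2B^j)$ and $|D^2v_j|\le C/r_j$ there, while $|P-\xi_j|\le L/4$ in $B^j$. This proves the first assertions.

Suppose that $B^i$ meets $B^j$. By (b), $v_i-v_j$ solves in $2B^i\cap2B^j$ a uniformly elliptic linear system whose coefficients are $C/r_j$-Lipschitz. Interior $W^{2,2}$ estimates and (a) give
\[
\int_{B^i\cap B^j}\Big(\frac{|Dv_i-Dv_j|}{r_j}+|D^2v_i-D^2v_j|\Big)\le\frac{C}{r_j^2}\int_{2B^i\cap2B^j}|v_i-v_j|\le C|\mu|(20B^j).
\]
Hence
\[
\cE:=C\sum_j1_{B^j}\Big(\frac{|P-Dv_j|}{r_j}+|DP-D^2v_j|\Big)
\]
satisfies the stated bound. In $B^j\cap\cO$ we have
\[
\big|\cB(P)DG(|P|)-\cB(Dv_j)DG(|Dv_j|)\big|\le\cE,\qquad|DP|^2\le|D^2v_j|^2+\cE/r_j .
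\]
Test \eqref{eq:uh} for $v_j$ with $\chi_j\vp$, insert these inequalities and sum over $j$. This gives \eqref{eq:glue}, after enlarging the constant in $\cE$.
\end{proof}

\subsection{A logarithmic estimate}

\begin{prop}\label{prop:log}
There are $C>0$ and $0<\delta\le\min\{1,G(L)-G(3L/4)\}$ with the following property. Let $\phi:\R^d\to\R$ be $4$-Lipschitz with $-1/2\le\phi\le7/2$ on $2Q_0$, and suppose that
\[
\cO:=\{(z,s):\ z\in\inte2Q_0,\ \phi(z)<s<10\}
\]
is tame. Let $\ve>0$ and $W:=G(L)+2\ve-G(|P|)$. Assume that
\[
\ve\le W\le\delta\ \text{ in }\cO,\qquad W\le3\ve\ \text{ in }\cO\cap\{s\ge1\},\qquad|\mu|(\cO^*)\le\ve^2 .
\]
Then
\[
\int_{Q_0}\liminf_{s\downarrow\phi(z)}\,\log\frac{W(z,s)}{\ve}\,dz\le C .
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} Flattening. Let $\vartheta$ be a standard mollifier supported in the ball of radius $1/8$ of $\R^d$, and put
\[
\Phi(z,t):=\big(z,\ t+\phi*\vartheta_t(z)\big),\qquad z\in\tfrac32Q_0,\quad0<t\le4 .
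\]
Then $1/2\le\partial_t\Phi_n\le3/2$. So $\Phi$ is bi-Lipschitz, takes values in $\cO$, and satisfies $\dist(\Phi(z,t),S)\ge ct$. Also $\Phi_n\ge1$ for $t\ge3$. Every second derivative of $\Phi$ has the form $t^{-1}D\phi*\wt\vartheta_t$, with a smooth compactly supported kernel $\wt\vartheta$ of mean zero. By this and Plancherel's theorem,
\begin{equation}\label{eq:LP}
t|D^2\Phi|\le C,\qquad\int_0^4\int_{\frac32Q_0}t|D^2\Phi|^2\,dz\,dt\le C .
\end{equation}
In the variables $(z,t)$ set
\[
\psi:=\log\frac{W\circ\Phi}{\ve}\ge0,\qquad\Gamma:=|DP|\circ\Phi,\qquad\mathsf B:=(\det D\Phi)\,D\Phi^{-1}\,\cB(P\circ\Phi)\,D\Phi^{-T}.
\]
The matrix $\mathsf B$ is bounded and uniformly elliptic, and $|D\mathsf B|\le C(\Gamma+|D^2\Phi|)\le C/t$.

\textbf{Step 2.} Testing. Fix $0<\tau<1$ and let $\rho:=(t-\tau)_+$. Let $\chi=\chi_1(z)\chi_2(t)$ be a smooth cutoff that equals $1$ on $Q_0\times[0,3]$ and is supported in $\inte(\frac32Q_0)\times[0,4)$. Put $\vp_0:=\rho\chi^2/\mathsf B_{nn}$, and use $\vp:=(\vp_0\circ\Phi^{-1})/W$ in \eqref{eq:glue}. We have $|D\vp|+\vp/\dist(\cdot,S)\le C\ve^{-2}$, so the term with $\cE$ is at most $C$. Since $DW=-DG(|P|)$ and $W\le\delta$, we obtain
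\begin{equation}\label{eq:test}
c\int\rho\chi^2\Big(|D\psi|^2+\frac{\Gamma^2}{\delta}\Big)\le\int\mathsf BD\psi\cdot D\vp_0+C .
\end{equation}
With $\beta_i:=\chi^2\mathsf B_{ni}/\mathsf B_{nn}$, the integral on the right equals
\[
\int_{\{t>\tau\}}\chi^2\partial_t\psi+\sum_{i=1}^d\int_{\{t>\tau\}}\beta_i\,\partial_i\psi+\int\rho\,\mathsf BD\psi\cdot D\Big(\frac{\chi^2}{\mathsf B_{nn}}\Big).
\]
As $\psi\le\log3$ for $t\ge3$, the first term is at most $C-\int_{Q_0}\psi(z,\tau)\,dz$. In the second term we write $1=\partial_t\rho$ and integrate by parts in $t$ and then in $z_i$. This gives
\[
\int_{\{t>\tau\}}\beta_i\,\partial_i\psi=\int\rho\,(\partial_i\beta_i\,\partial_t\psi-\partial_t\beta_i\,\partial_i\psi),
\]
an identity which extends to $\psi\in C^1$ by approximation. So the last two terms are bounded by
\[
C\int\rho\chi|D\psi|\big(\chi\Gamma+\chi|D^2\Phi|+|D\chi|\big).
\]
By Young's inequality and \eqref{eq:LP}, inequality \eqref{eq:test} now yields
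\[
\int_{Q_0}\psi(z,\tau)\,dz+\Big(\frac c\delta-C\Big)\int\rho\chi^2\Gamma^2\le C,
\]
with $c,C$ independent of $\delta,\ve,\tau$. Choose $\delta\le c/C$, let $\tau\to0$ and apply Fatou's lemma.
\end{proof}

\section{Extremal blow-ups}\label{sec:blow}

In this section we make the two extremal choices. The main result is Proposition~\ref{prop:ext}. We fix a solution $u$ to \eqref{eq:mu} with $|Du|\le M$, and a compact set $S\subset\Omega$ such that $|\mu|(S)>0$ and
\begin{equation}\label{eq:low}
|\mu|(B_r(x))\ge c_0r^d\qquad\text{for }x\in S,\quad0<r<r_0,
\end{equation}
where $c_0,r_0>0$.

\subsection{The family of blow-ups}

Let $\sigma$ be the restriction of $|\mu|$ to $S$. By the Besicovitch differentiation theorem there are $x_0\in S$ and a unit vector $e\in\R^m$ such that the measure
\[
\omega:=|\mu-e\sigma|
\]
satisfies $\omega(B_r(x_0))=o(|\mu|(B_r(x_0)))$. Note that $\omega=|\mu|$ off $S$. By Lemma~\ref{lem:basic}(i), for every ball $B_r\Subset\Omega$,
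\begin{equation}\label{eq:up}
|\mu|(B_r)-\omega(B_r)\le\sigma(B_r)\le Cr^d+\omega(B_r).
\end{equation}
In particular $\omega(B_r(x_0))=o(r^d)$.

We call a sequence $(x_k,r_k)$ \emph{admissible} if $x_k\in S$, $r_k\to0$ and
\[
r_k^{-d}\,\omega(B_{Rr_k}(x_k))\to0\quad\text{for every }R>0 .
\]
For example, $(x_0,1/k)$ is admissible. We denote by $u_k,\mu_k,\sigma_k,\omega_k,S_k$ the objects rescaled as in \eqref{eq:scale}. A \emph{blow-up} is a locally uniform limit $v$ of $u_k$ along an admissible sequence. Every admissible sequence has a subsequence that generates one. For closed sets, $S_k\to F$ means that $\dist(\cdot,S_k)\to\dist(\cdot,F)$ locally uniformly.

\begin{lem}\label{lem:blow}
\begin{enumerate}[(i)]
\item Every blow-up $v$ solves $-\dv\cA(Dv)=e\sigma_v$ in $\R^n$ for a measure $\sigma_v\ge0$. Its support $F_v$ contains $0$, and
\[
c_0r^d\le\sigma_v(B_r(y))\le Cr^d\qquad\text{for }y\in F_v,\quad r>0 .
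\]
Along the generating sequence, $\sigma_k\rightharpoonup\sigma_v$, $S_k\to F_v$, and $Du_k\to Dv$ in $L^1_{\rm loc}$.
\item If $v$ is a blow-up, $y\in F_v$ and $r>0$, then $v_{y,r}$ is a blow-up.
\item Every sequence of blow-ups $v^i$ has a subsequence that converges to a blow-up $v$. Along it, $\sigma_{v^i}\rightharpoonup\sigma_v$, $F_{v^i}\to F_v$, and $Dv^i\to Dv$ locally uniformly off $F_v$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:up}, the measures $\sigma_k$ are locally bounded, and each weak limit obeys the upper bound. By Lemma~\ref{lem:basic}(iii), $Du_k\to Dv$ and the limit measure is determined by $v$ through the system. By \eqref{eq:low} and \eqref{eq:up}, the lower bound holds at every limit point of points $y_k\in S_k$, so such points lie in $F_v$. Conversely, every point of $F_v$ is a limit of points of $S_k$, because $\sigma_k$ is carried by $S_k$.

(ii) Choose $y_k\in S_k$ with $y_k\to y$. Then $(x_k+r_ky_k,rr_k)$ is admissible and generates $v_{y,r}$.

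(iii) A subsequence converges locally uniformly, and a diagonal choice shows that the limit is a blow-up. The argument for (i) gives convergence of the measures and their supports. Proposition~\ref{prop:reg} gives convergence of the gradients.
\end{proof}

\subsection{Maximal gradient and minimal density}

From now on
\[
L:=\sup\{|Dv(y)|:\ v\text{ is a blow-up},\ y\notin F_v\}.
\]
Since $F_v$ is Lebesgue null and $\sigma_v\ne0$, we have $0<L\le M$. A component $U$ of $\R^n\setminus F_v$ is \emph{extremal} if $|Dv|=L$ at some point of $U$. By Lemma~\ref{lem:uh}, $Dv$ is then constant in $U$. A blow-up $v$ is \emph{flat with density $\theta$} if $\sigma_v=\theta\cH^d|_H$ for a hyperplane $H$, and one of the two components of $\R^n\setminus H$ is extremal.

\begin{prop}\label{prop:ext}
There is a flat blow-up whose density $\theta_0>0$ is least among all flat blow-ups. Every extremal component $U$ of a blow-up $v$ has locally finite perimeter, and
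\begin{equation}\label{eq:theta}
\sigma_v\ge\theta_0\,\cH^d|_{\partial^*U}.
\end{equation}
\end{prop}

\begin{proof}
Choose blow-ups $v^i$ and points $y^i\notin F_{v^i}$ with $|Dv^i(y^i)|\to L$. After rescaling about a nearest point of $F_{v^i}$, we may assume $|y^i|=\dist(y^i,F_{v^i})=1$. Lemma~\ref{lem:blow}(iii) then gives a blow-up with an extremal component.

Now let $U$ be any extremal component of any blow-up $v$. By Lemma~\ref{lem:blow}(i), $\sigma_v=\theta\,\cH^d|_{F_v}$ for a function $\theta$ lying between two positive constants that do not depend on $v$. As $\partial U\subset F_v$, the set $U$ has locally finite perimeter. Its complement has positive Lebesgue measure, since otherwise $v$ would be affine and $\sigma_v=0$. Hence $\cH^d(\partial^*U)>0$.

At $\cH^d$-a.e. $y\in\partial^*U$ the following hold. The rescalings of $U$ converge in $L^1_{\rm loc}$ to a half-space, bounded by a hyperplane $H$. The rescalings of $\sigma_v|_{\partial^*U}$ converge to $\theta(y)\cH^d|_H$. The rest of $\sigma_v$ has zero $d$-density. At such a point, Lemma~\ref{lem:blow}(ii) and (iii) show that a subsequential limit of $v_{y,r}$, as $r\to0$, is a flat blow-up with density $\theta(y)$.

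So flat blow-ups exist, and \eqref{eq:theta} holds with $\theta_0$ the infimum of their densities. The infimum is positive by Lemma~\ref{lem:blow}(i) and is attained by Lemma~\ref{lem:blow}(iii).
\end{proof}

\subsection{Convergence of the regularized gradient}

Let $P$ be the field of Section~\ref{ssec:P} for the present $S$, $L$ and $M$, and put $P_k(y):=P(x_k+r_ky)$.

\begin{lem}\label{lem:P}
Let an admissible sequence generate $v$, and let $K\subset\R^n\setminus F_v$ be compact. Then $P_k\to Dv$ uniformly on $K$. For large $k$, every rescaled Whitney ball that meets $K\cap\{|P_k|\ge3L/4\}$ is tame.
\end{lem}

\begin{proof}
It suffices to consider a sequence of rescaled Whitney balls $B^{j_k}$ converging to a ball with centre $y\notin F_v$ and radius $\kappa\dist(y,F_v)$. The map $v$ competes in the definition of the rescaled $v_{j_k}$. So $\int_{3B^{j_k}}|v_{j_k}-v|\le2\int_{3B^{j_k}}|u_k-v|\to0$. By Proposition~\ref{prop:reg},
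\[
\sup_{\frac52B^{j_k}}|Dv_{j_k}-Dv|\to0,
\]
which proves the first claim.

Suppose that $B^{j_k}$ meets $K\cap\{|P_k|\ge3L/4\}$. By \eqref{eq:kappa}, the matrix $\xi:=Dv(y)$ satisfies $5L/8\le|\xi|\le L$. Property (b) follows from \eqref{eq:kappa} and the last display, applied also to the neighbouring balls. Moreover $|\mu_k|(8B^{j_k})=\omega_k(8B^{j_k})\to0$ and $Du_k\to Dv$ in $L^1_{\rm loc}$. By \eqref{eq:kappa}, Proposition~\ref{prop:approx} applies for large $k$ and gives (a).
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{theo:rect}]
The statement is local, so we assume $|Du|\le M$. By Lemma~\ref{lem:basic}(i), $|\mu|\ll\cH^d$. Suppose that the theorem fails. Then there is a compact set $S\subset\Sigma$ with $|\mu|(S)>0$ that satisfies \eqref{eq:low} and meets every rotated Lipschitz graph in a $|\mu|$-null set. By \eqref{eq:low}, $\cH^d|_S\le C|\mu|$, so $S$ is purely unrectifiable.

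We use the notation of Section~\ref{sec:blow}. Fix an admissible sequence generating a flat blow-up with density $\theta_0$. After a rotation, its hyperplane is $\{x_n=0\}$ and the upper half-space is extremal. Below, $k$ is large and $o(1)$ refers to $k\to\infty$. We pass to subsequences without comment.

\medskip\noindent\textbf{Step 1.} Flat cubes. Let
\[
Z_k:=S_k\cap[-20,20]^n,\qquad\nu_k:=\pi_\#(\sigma_k|_{Z_k}).
\]
By Lemma~\ref{lem:blow}(i),
\begin{equation}\label{eq:total}
\sup_{Z_k}|x_n|\to0,\qquad\nu_k(Q_0)\to\theta_0 .
\end{equation}
Choose $R_k\to\infty$ and positive $\gamma_k\to0$ with $\omega_k(B_{R_k})\le\gamma_k^2$, and let $\omega_k':=\pi_\#(\omega_k|_{B_{R_k}})$. The weak type inequality gives
\begin{equation}\label{eq:max}
|\{\cM\omega_k'>\gamma_k\}|\le C\gamma_k .
\end{equation}
Let $0<\eta\le1/50$ be a constant, depending only on $n$, $c_0$ and $g(M)$, to be fixed in Step 2. A dyadic cube $I\subset Q_0$ is \emph{flat} (for the index $k$) if
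\begin{enumerate}[(F1)]
\item $Z_k$ meets $\pi^{-1}(I)$, and the oscillation of $x_n$ on $Z_k\cap\pi^{-1}(3I)$ is at most $\eta\ell_I$;
\item $\cM\omega_k'\le\gamma_k$ at some point of $I$.
\end{enumerate}
For a flat cube choose $y_I\in Z_k\cap\pi^{-1}(I)$, let $h_I$ be its last coordinate, and put
\[
T_I:=2I\times[h_I+\ell_I/4,\ h_I+3\ell_I].
\]
By (F1), $\dist(T_I,S_k)\ge\ell_I/5$. We also put $T:=2Q_0\times[1/8,10]$.

Suppose that $I_k$ is flat for the index $k$. By (F2), $\omega_k(B_{R\ell_{I_k}}(y_{I_k}))\le C(R)\gamma_k\ell_{I_k}^d$ for each fixed $R$ and large $k$. So a further rescaling with centre $y_{I_k}$ and factor $\ell_{I_k}$ gives an admissible sequence. We call this \emph{blowing up along $I_k$}. By Lemma~\ref{lem:P} and the definition of $L$, it follows that $|P_k|\le L+o(1)$ on $T_I$, uniformly over flat cubes. Also $|P_k|\to L$ uniformly on $T$. Hence there are $\ve_k\to0$, with $\ve_k\ge\gamma_k$, such that $W_k:=G(L)+2\ve_k-G(|P_k|)$ satisfies
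\begin{equation}\label{eq:W}
W_k\ge\ve_k\ \text{ on $T_I$ for every flat $I$},\qquad\ve_k\le W_k\le3\ve_k\ \text{ on }T .
\end{equation}

\medskip\noindent\textbf{Step 2.} Separation. Let $I_k$ be flat cubes with $\min_{T_{I_k}}W_k\to0$. Let $v$ be a blow-up along $I_k$, and let $I_\infty$ be the unit cube to which the rescaled $I_k$ converge. For $A\subset\R^d$ write $Z(A):=A\times(-4,4)$. We claim that $v$ has an extremal component $U$, containing $\inte(3I_\infty)\times(\eta,4)$, such that for all open $A\subset\inte3I_\infty$
\begin{equation}\label{eq:chain}
\sigma_v(Z(A))\ge\theta_0\,\cH^d(\partial^*U\cap Z(A))\ge\theta_0\int_{\partial^*U\cap Z(A)}N_U\cdot e_n\,d\cH^d=\theta_0|A| .
\end{equation}

By (F1), $F_v\cap Z(\inte3I_\infty)$ lies in the slab $\{|x_n|\le\eta\}$. The part of the cylinder above the slab lies in one component $U$ of $\R^n\setminus F_v$. This component is extremal, by Lemma~\ref{lem:P} and because $\min_{T_{I_k}}W_k\to0$. Let $\xi$ be the value of $Dv$ in $U$.

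The part of the cylinder below the slab also lies in one component. Suppose that this is $U$ again. Take a cutoff $\vp\ge0$ supported in the cylinder, equal to $1$ on $2I_\infty\times[-1,1]\supset B_{1/2}(0)$, with $|D\vp|\le C(n)$. Then
\[
2^{-d}c_0\le\int\vp\,d\sigma_v=\int(\cA(Dv)-\cA(\xi)):(e\otimes D\vp)\le C(n)g(M)\,\eta,
\]
since the integrand vanishes outside the slab. We fix $\eta$ so small that this is impossible.

Thus, within the cylinder, $1_U$ equals $1$ above the slab and $0$ below it. The Gauss--Green formula gives the equality in \eqref{eq:chain}, and \eqref{eq:theta} gives the first inequality.

\medskip\noindent\textbf{Step 3.} The stopping time. Let $\delta$ be as in Proposition~\ref{prop:log}. A dyadic cube $I\subset Q_0$ is \emph{good} if every dyadic $I'$ with $I\subset I'\subset Q_0$ is flat and satisfies $W_k\le\delta$ on $T_{I'}$. The maximal cubes that are not good are the \emph{stopping cubes}. Each fixed dyadic cube is good for large $k$, by \eqref{eq:max} and Lemmas~\ref{lem:blow}(i) and~\ref{lem:P}. So the sides of the stopping cubes tend to zero uniformly.

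Suppressing $k$ from the notation, define on $\R^d$
\[
t_I(z):=\ell_I+4\dist(z,I),\qquad\vr(z):=\inf_{I\text{ good}}t_I(z),\qquad\phi(z):=\inf_{I\text{ good}}\big(h_I+t_I(z)\big).
\]
Both $\vr$ and $\phi$ are $4$-Lipschitz. We have $\vr\le1$ on $Q_0$ and $-1/2\le\phi\le7/2$ on $2Q_0$.

Let $I,I'$ be good, and let $I''$ be the smallest dyadic cube containing $I$ with $I'\subset3I''$. Then $\ell_{I''}\le2(\ell_I+\ell_{I'}+\dist(I,I'))$. So (F1) for $I''$ gives $|h_I-h_{I'}|\le2\eta(t_I(z)+t_{I'}(z))$ for every $z$. Taking infima over $I'$ and using $\vr\le t_I$, we obtain
\begin{equation}\label{eq:phi}
|\phi(z)-h_I-\vr(z)|\le4\eta\,t_I(z)\qquad\text{for every good $I$ and every $z$}.
\end{equation}

If $z\in Q_0$ and $\vr(z)=0$, then \eqref{eq:phi} shows that $(z,\phi(z))$ is a limit of points $y_I$, and so belongs to $S_k$. Since $S_k$ is purely unrectifiable,
\begin{equation}\label{eq:null}
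\vr>0\quad\text{a.e. in }Q_0 .
\end{equation}
In particular the stopping cubes cover almost all of $Q_0$.

If $z\in Q_0$ and $\vr(z)>0$, choose a good $I$ with $t_I(z)<2\vr(z)$. Let $I(z)\supset I$ be the dyadic cube with $\ell_{I(z)}\le t_I(z)<2\ell_{I(z)}$. It is good, and $t_{I(z)}(z)\le3\ell_{I(z)}$. By \eqref{eq:phi},
\begin{equation}\label{eq:Iz}
\tfrac12\ell_{I(z)}<\vr(z)<2\ell_{I(z)},\qquad(z,\phi(z))\in T_{I(z)} .
\end{equation}

\medskip\noindent\textbf{Step 4.} The gradient is almost maximal on most of the graph. Let $\cO$ be the domain above $\phi$ from Proposition~\ref{prop:log}. If $(z,s)\in\cO$, then $t:=s-h_I>t_I(z)$ for some good $I$. If $t\ge1$, then $(z,s)\in T$. Otherwise $(z,s)\in T_{I'}$, where $I'\supset I$ is the dyadic cube with $\ell_{I'}\le t<2\ell_{I'}$.

So $\cO$ is covered by $T$ and the boxes $T_I$ of good cubes. By \eqref{eq:W}, $\ve_k\le W_k\le\delta$ in $\cO$, and hence $|P_k|\ge3L/4$ there. It follows that $\cO$ is tame for large $k$. Otherwise Lemma~\ref{lem:P} would fail, either on $T$ or after blowing up along a sequence of good cubes. Finally $|\mu_k|(\cO^*)=\omega_k(\cO^*)\le\ve_k^2$.

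Proposition~\ref{prop:log} therefore applies. By \eqref{eq:Iz}, $W_k$ is continuous at $(z,\phi(z))$ when $\vr(z)>0$. By Chebyshev's inequality, \eqref{eq:max} and \eqref{eq:null}, the set
\[
X_k:=\big\{z\in Q_0:\ \vr(z)>0,\ \ W_k(z,\phi(z))\le\sqrt{\ve_k},\ \ \cM\omega_k'(z)\le\gamma_k\big\}
\]
satisfies $|Q_0\setminus X_k|\to0$.

\medskip\noindent\textbf{Step 5.} There is no excess mass. Let $\mathcal J_k$ be the family of maximal dyadic cubes $J\subset Q_0$ with $20\ell_J\le\inf_J\vr$. They partition $Q_0\cap\{\vr>0\}$. By maximality and the Lipschitz bound,
\[
20\ell_J\le\vr\le48\ell_J\quad\text{on }J .
\]
We claim that
\begin{equation}\label{eq:J}
\nu_k(J)\ge(\theta_0-o(1))|J|\quad\text{uniformly over the cubes $J\in\mathcal J_k$ that meet $X_k$}.
\end{equation}
Indeed, take any $J_k\in\mathcal J_k$ and $z_k\in J_k\cap X_k$. By \eqref{eq:Iz}, Step 2 applies to the cubes $I(z_k)$. Also $z_k\in2I(z_k)$ and $1/96\le\ell_{J_k}/\ell_{I(z_k)}\le1/10$. So the rescaled $J_k$ converge to a nondegenerate cube inside $\inte3I_\infty$. Now \eqref{eq:chain} and lower semicontinuity of mass on open sets give \eqref{eq:J}.

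Define a measure on $Q_0$ by
\[
\alpha_k:=\nu_k|_{Q_0\cap\{\vr=0\}}+\sum_{J\in\mathcal J_k}\big(\nu_k(J)-\theta_0|J|\big)_+\frac{1_J}{|J|}\,dz .
\]
By \eqref{eq:null}, its total mass is
\[
\nu_k(Q_0)-\theta_0+\sum_{J\in\mathcal J_k}\big(\theta_0|J|-\nu_k(J)\big)_+ .
\]
This tends to zero by \eqref{eq:total} and \eqref{eq:J}, because the cubes that miss $X_k$ have total measure $o(1)$.

\medskip\noindent\textbf{Step 6.} Conclusion. The middle halves $\frac12I$ of the stopping cubes $I\subset\frac12Q_0$ have total measure $4^{-d}$. By Steps 4 and 5 and the weak type inequality, we can find such a cube $I_k$ and a point $z_k\in\frac12I_k\cap X_k$ with $\cM\alpha_k(z_k)\to0$. For large $k$ we have $5I_k\subset Q_0$. The parent $\hat I_k$ of $I_k$ is good, and $5I_k\subset3\hat I_k$.

On $5I_k$ we have $\vr\le t_{\hat I_k}\le10\ell_{I_k}$. So every $J\in\mathcal J_k$ that meets $\inte5I_k$ is smaller than $I_k$ and is contained in $5I_k$. Consequently
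\begin{equation}\label{eq:tight}
\nu_k(\inte5I_k)\le\theta_0|5I_k|+\alpha_k(5I_k)\le(\theta_0+o(1))|5I_k| .
\end{equation}

A good cube either contains $\hat I_k$ or is disjoint from $I_k$. Hence $\ell_{I_k}\le\vr(z_k)\le2\ell_{I_k}$, and \eqref{eq:phi} gives $(z_k,\phi(z_k))\in T_{\hat I_k}$. Since $z_k\in X_k$, Step 2 applies to the cubes $\hat I_k$. Let $v$ and $U$ be as in that step, let $I^*$ be the limit of the rescaled $I_k$, and put $A:=\inte5I^*$.

By \eqref{eq:tight}, $\sigma_v(Z(A))\le\theta_0|A|$. So equality holds throughout \eqref{eq:chain}. In particular $N_U=e_n$ a.e. on $\partial^*U\cap Z(A)$, and $1_U$ is a nondecreasing function of $x_n$ alone in $Z(A)$. Thus there is $h\in[-\eta,\eta]$ with
\[
\sigma_v|_{Z(A)}=\theta_0\,\cH^d|_{A\times\{h\}},\qquad F_v\cap Z(A)=A\times\{h\},\qquad A\times(h,4)\subset U .
\]

We now check that $I_k$ is good for large $k$. After rescaling, the points of $Z_k$ over $3I_k$ have heights in $[-\eta,\eta]$, by (F1) for $\hat I_k$. Their limit points lie in $F_v\cap Z(A)$, so their heights converge uniformly to $h$. The point of $F_v$ over the centre of $I^*$ is a limit of points of the rescaled $Z_k$. Hence (F1) holds for $I_k$. Condition (F2) holds at $z_k$. Finally, the rescaled boxes $T_{I_k}$ converge to a compact subset of $U$, so $\sup_{T_{I_k}}W_k\to0$ by Lemma~\ref{lem:P}.

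Thus the stopping cube $I_k$ is good, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
By \eqref{eq:dens} and the differentiation theorem, $|\mu|$ has positive lower $d$-density $|\mu|$-almost everywhere. If a solution is Lipschitz in a ball, then $|\mu|$ is rectifiable in that ball by Theorem~\ref{theo:rect}. As it is carried by a purely unrectifiable set, it vanishes there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rem}]
Let $E$ be purely unrectifiable, and let $u$ be locally Lipschitz in $\Omega'$ and $\cA$-harmonic off $E$. By Lemma~\ref{lem:basic}(ii), $u$ locally solves \eqref{eq:mu} with $\mu=f\,\cH^d|_E$ and $f$ bounded. Corollary~\ref{coro} gives $\mu=0$.

If $E$ is not purely unrectifiable, take $u=(v,0,\dots,0)$ with $v$ from Proposition~\ref{prop:conv}. This shows that $E$ is not removable.
\end{proof}

\appendix

\section{Lipschitz solutions with rectifiable data}\label{app}

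\begin{prop}\label{prop:conv}
Let $E\subset\Omega$ be relatively closed and not purely unrectifiable. Then there are an open set $\Omega'\subset\Omega$ and a Lipschitz function $v:\Omega'\to\R$ such that $-\dv\cA(Dv)$ is a nonzero measure supported in $E$.
\end{prop}

\begin{proof}
Let $\lambda>0$ be a small constant depending on $n$ and $g$. The set $E$ meets some $C^1$ graph in positive measure. We rotate and dilate about a density point. We may then assume that $E$ contains a compact set $K\subset\{x_n=\gamma(z)\}$ with $\pi K\subset Q_0$ and $|\pi K|\ge1/2$, where $\gamma$ is $\lambda$-Lipschitz and supported in $3Q_0$.

\textbf{Step 1.} A uniformly elliptic problem. Choose $\hat g\in C^1$ that equals $g$ on $[1/2,3/2]$, is linear near $0$, and satisfies $c\le\hat g'\le C$. Let $\hat\cA$ be the corresponding field on $\R^n$, and put $b(\zeta):=\hat\cA(e_n+\zeta)-\hat\cA(e_n)$.

Let $f$ be bounded, compactly supported and of mean zero. There is a solution $w$ to $-\dv b(Dw)=f$ in $\R^n$ with $Dw\in L^2$, unique up to a constant. It satisfies $D^2w\in L^2$. Each directional derivative of $w$ solves a uniformly elliptic linear equation whose right-hand side is the corresponding derivative of $f$. By De Giorgi's theory, $Dw$ is continuous and
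\begin{equation}\label{eq:loc}
\sup_{B_r}|Dw|\le C\Big(\fint_{B_{2r}}|Dw|^2\Big)^{1/2}+Cr\|f\|_{L^\infty(B_{2r})}
\end{equation}
for every ball. So $Dw\to0$ at infinity, and the maximum principle gives $\|Dw\|_\infty=\sup_{\spt f}|Dw|$.

\textbf{Step 2.} An estimate on slices. Let $\Phi(z,t):=(z,t+\gamma*\vartheta_{|t|}(z))$, with $\vartheta$ as in Proposition~\ref{prop:log}. Put
\[
\wt w:=w\circ\Phi,\qquad\wt f:=(f\circ\Phi)\det D\Phi,\qquad N:=\int_\R\|\wt f(\cdot,t)\|_{L^2(\R^d)}\,dt .
\]
Suprema in $t$ below are essential suprema. We claim that
\begin{equation}\label{eq:slice}
\sup_t\|D\wt w(\cdot,t)\|_{L^2(\R^d)}\le C\big(N+\lambda\|Dw\|_\infty\big).
\end{equation}

We have $-\dv\mathsf s=\wt f$, where $\mathsf s=\beta(D\Phi,D\wt w)$. The function $\beta(X,\zeta)$ is uniformly monotone and Lipschitz in $\zeta$, vanishes at $\zeta=0$, and is $C|\zeta|$-Lipschitz in $X$. Let a hat denote the Fourier transform in $z$, write $\tau_yY:=Y(z+y,t)-Y(z,t)$, and set
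\[
[Y]^2:=\int_\R\int_{\R^d}|k|\,|\hat Y(k,t)|^2\,dk\,dt=c\int_{\R^d}\|\tau_yY\|_{L^2(\R^n)}^2\,\frac{dy}{|y|^n}.
\]
By Plancherel's theorem, $[D\Phi-\mathrm{Id}]\le C\|D\gamma\|_2\le C\lambda$. Since $(Dw)\circ\Phi\in W^{1,2}\cap L^\infty$, it follows that $[D\wt w]<\infty$. Test the equation $-\dv\tau_y\mathsf s=\tau_y\wt f$ with $\tau_y\wt w$ and integrate against $|y|^{-n}dy$. This gives
\[
[D\wt w]^2+[\mathsf s]^2\le C\lambda^2\|Dw\|_\infty^2+CN\sup_t\|D_z\wt w(\cdot,t)\|_2 .
\]
Next, $\partial_tD_z\wt w=D_z\partial_t\wt w$ and $\partial_t\mathsf s_n=-\sum_{i\le d}\partial_i\mathsf s_i-\wt f$. For each frequency $k$, apply the inequality $\sup_t|a|^2\le2\int|a||a'|\,dt$ to the Fourier transforms of $D_z\wt w$ and $\mathsf s_n$. Integrating in $k$ and using Minkowski's inequality, we get
\[
\sup_t\|D_z\wt w(\cdot,t)\|_2\le C[D\wt w],\qquad\sup_t\|\mathsf s_n(\cdot,t)\|_2\le C([\mathsf s]+N).
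\]
Monotonicity gives $|D\wt w|\le C(|D_z\wt w|+|\mathsf s_n|)$. Together these estimates prove \eqref{eq:slice}.

\textbf{Step 3.} Choice of the datum. Let $r$ be a small power of $1/2$. Choose one point $x_i\in K$ over each dyadic cube of side $r$ that meets $\pi K$. The number of these points lies between $r^{-d}/2$ and $r^{-d}$. Let $B:=B_1(3e_n)$. For weights $a=(a_i)$ with $0\le a_i\le\lambda$, put
\[
f_a:=\sum_ia_i\big(r^{-1}1_{B_r(x_i)}-r^d1_B\big).
\]
This function has mean zero, and $N\le C\lambda$. Let $w_a$ be the solution from Step 1. By monotonicity, $Dw_a\in L^2$ depends continuously on $a$.

Fix a continuous function $\zeta:[0,\infty)\to[0,\lambda]$ that equals $\lambda$ on $[0,\lambda]$ and vanishes on $[2\lambda,\infty)$. By Brouwer's theorem there are weights with
\[
a_i=\zeta\Big(\fint_{B_{2r}(x_i)}|Dw_a|^2\Big)\quad\text{for all }i .
\]
If $a_i>0$, then \eqref{eq:loc} gives $|Dw_a|\le C\sqrt\lambda$ on $B_r(x_i)$. By \eqref{eq:loc} and \eqref{eq:slice}, $|Dw_a|\le C\lambda(1+\|Dw_a\|_\infty)$ on $B$. For small $\lambda$, the maximum principle now yields $\|Dw_a\|_\infty\le1/2$.

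The balls $B_{2r}(x_i)$ have bounded overlap and lie in $\Phi(\{|t|\le Cr\})$. So \eqref{eq:slice} gives
\[
\sum_i\fint_{B_{2r}(x_i)}|Dw_a|^2\le C\lambda^2r^{-d}.
\]
Hence $a_i<\lambda$ for at most $C\lambda r^{-d}\le r^{-d}/4$ indices. The positive part of $f_a$ therefore has mass between $c\lambda$ and $C\lambda$.

The function $v_r:=x_n+w_a-w_a(0)$ satisfies $1/2\le|Dv_r|\le3/2$, and so $-\dv\cA(Dv_r)=f_a$. Let $r\to0$ along a subsequence and apply Lemma~\ref{lem:basic}(iii). The limit $v$ is Lipschitz, and in $\Omega':=\Omega\setminus\overline B$ its datum is a nonzero measure supported in $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Ba} P. Baroni, Riesz potential estimates for a general class of quasilinear equations, \emph{Calc. Var. Partial Differential Equations} 53 (2015).

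\bibitem{CKW} I. Chlebicka, M. Kim and M. Weidner, Gradient Riesz potential estimates for a general class of measure data quasilinear systems, arXiv:2307.15525.

\bibitem{Da} G. David, Unrectifiable 1-sets have vanishing analytic capacity, \emph{Rev. Mat. Iberoam.} 14 (1998).

\bibitem{DJ} G. David and D. Jerison, Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals, \emph{Indiana Univ. Math. J.} 39 (1990).

\bibitem{DM} G. David and P. Mattila, Removable sets for Lipschitz harmonic functions in the plane, \emph{Rev. Mat. Iberoam.} 16 (2000).

\bibitem{DMay} G. David and S. Mayboroda, Good elliptic operators on Cantor sets, \emph{Adv. Math.} 383 (2021).

\bibitem{DSV} L. Diening, B. Stroffolini and A. Verde, Everywhere regularity of functionals with $\varphi$-growth, \emph{Manuscripta Math.} 129 (2009).

\bibitem{ENV} V. Eiderman, F. Nazarov and A. Volberg, The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$, \emph{J. Anal. Math.} 122 (2014).

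\bibitem{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{KP} C. Kenig and J. Pipher, The Dirichlet problem for elliptic equations with drift terms, \emph{Publ. Mat.} 45 (2001).

\bibitem{KZ} T. Kilpel\"ainen and X. Zhong, Removable sets for continuous solutions of quasilinear elliptic equations, \emph{Proc. Amer. Math. Soc.} 130 (2002).

\bibitem{KM13} T. Kuusi and G. Mingione, Linear potentials in nonlinear potential theory, \emph{Arch. Ration. Mech. Anal.} 207 (2013).

\bibitem{KM18} T. Kuusi and G. Mingione, Vectorial nonlinear potential theory, \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem{Ma} P. Mattila, A class of sets with positive length and zero analytic capacity, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 10 (1985).

\bibitem{MMV} P. Mattila, M. Melnikov and J. Verdera, The Cauchy integral, analytic capacity, and uniform rectifiability, \emph{Ann. of Math.} 144 (1996).

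\bibitem{MP} P. Mattila and P. V. Paramonov, On geometric properties of harmonic $\mathrm{Lip}_1$-capacity, \emph{Pacific J. Math.} 171 (1995).

\bibitem{NTV1} F. Nazarov, X. Tolsa and A. Volberg, On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1, \emph{Acta Math.} 213 (2014).

\bibitem{NTV2} F. Nazarov, X. Tolsa and A. Volberg, The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions, \emph{Publ. Mat.} 58 (2014).

\bibitem{PPT} L. Prat, C. Puliatti and X. Tolsa, $L^2$-boundedness of gradients of single-layer potentials and uniform rectifiability, \emph{Anal. PDE} 14 (2021).

\bibitem{Pr} D. Preiss, Geometry of measures in $\R^n$: distribution, rectifiability, and densities, \emph{Ann. of Math.} 125 (1987).

\bibitem{To} X. Tolsa, Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions, arXiv:2607.16457.

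\bibitem{Uh} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems, \emph{Acta Math.} 138 (1977).

\end{thebibliography}

\end{document}
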